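\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\V}{\mathcal V}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\J}{\mathcal J}
\newcommand{\R}{\mathcal R}
\newcommand{\D}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\uu}{\mathbf u}
\newcommand{\dd}{\mathfrak d}
\newcommand{\pD}{{}^p\!D}
\newcommand{\pH}{{}^p\!H}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\CF}{CF}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\GL}{GL}

\title{Joint moments of higher order derivatives of twisted $L$-functions of arbitrary degree over function fields}
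\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\rho$ be a tame, pure, geometrically irreducible Galois representation of $\Fq(T)$ of any dimension $r\ge2$. We prove the Conrey--Farmer--Keating--Rubinstein--Snaith conjecture, with a power-saving error, for the $2k$-th moment of the twists of $L(s,\rho)$ by the even primitive characters to a single modulus. The field $\Fq$ is fixed, has any characteristic, and is large in terms of $kr$ only. We deduce that the conjecture of Keating and Wei on joint moments of higher order derivatives holds for these $L$-functions and for their Hardy $Z$-functions.
\end{abstract}

\section{Introduction}

Keating and Snaith \cite{KS} proposed that the moments of the Riemann zeta-function are those of the characteristic polynomial of a CUE matrix, up to an arithmetic factor. Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS} added the lower order terms, and asserted that the same law governs primitive $L$-functions of every degree.

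Keating and Wei \cite{KW} treated derivatives. For the characteristic polynomial $\Lambda_A$ of $A\in\mathbb U(N)$ they proved
\[
\int_{\mathbb U(N)}|\Lambda_A^{(n_1)}(1)|^{2M}|\Lambda_A^{(n_2)}(1)|^{2k-2M}dA\sim a_{k,M}(n_1,n_2)N^{k^2+2Mn_1+2(k-M)n_2}
\]
with explicit constants, and a similar formula with constants $b_{k,M}(n_1,n_2)$ for the analogue of Hardy's function. They conjectured that these constants give the joint moments of derivatives of $\zeta$ and $Z$. The matrix theory has since been extended to real exponents \cite{AGKW}. For $\zeta$ the conjecture is open when $k\ge3$; see \cite{DP} for lower bounds.

The difficulty of the $2k$-th moment of an $L$-function of degree $r$ is measured by $kr$. Over $\mathbb Q$, asymptotic formulae in the $t$-aspect or for twists to one modulus reach $kr=2$ \cite{Young,KMS}. Over $\Fq(T)$ with $q$ fixed, Tamam \cite{Tamam} and Andrade and Yiasemides \cite{AY} evaluated fourth moments of Dirichlet $L$-functions and their derivatives. Sawin \cite{Sawin1} derived all moments for $r=1$ and modulus $T^n$ from a cohomological hypothesis. All moments of the quadratic family are known for large fixed $q$ \cite{BDPW,MPPR}, by homological stability for braid groups; there the modulus varies. Twists of higher degree $L$-functions to one modulus have been studied as $q\to\infty$ \cite{HKR}, a limit in which the arithmetic factor disappears.

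Here we treat every degree $r\ge2$ and every $k$ over a fixed large field. We know of no earlier asymptotic formula of this kind when $kr\ge3$, including the second moment in degree three and the fourth moment for an elliptic curve.

\subsection{Main results}

Call an $\ell$-adic Galois representation $\rho$ of $\Fq(T)$ \emph{admissible} if it is geometrically irreducible, unramified outside finitely many places, tame at those places, and pure of weight $0$. Examples are the normalised symmetric powers of the Tate module of any non-isotrivial elliptic curve in characteristic at least $5$. By \cite{Laf}, every unitary cuspidal representation of $\GL_r$ that has depth zero everywhere and no non-trivial unramified self-twist also gives one.

Let $\rho$ have dimension $r$ and conductor $\mathfrak f$. Let $Q$ be monic of degree $n$ and prime to $\mathfrak f$, and let $\E$ denote the average over the even primitive characters $\chi$ modulo $Q$. With $\chi(\infty)=1$, put
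\[
\Lambda_\chi(u)=\prod_v\det\big(1-\chi(v)(q^{-1/2}u)^{\deg v}\,\mathrm{Frob}_v\,\big|\,\rho^{I_v}\big)^{-1},
\qquad L(s,\rho\otimes\chi)=\Lambda_\chi(q^{1/2-s}).
\]
By \cite{Deligne}, $\Lambda_\chi(u)=\det(1-u\Theta_\chi)$ with $\Theta_\chi\in\mathbb U(N)$, where $N=r(n-2)+\deg\mathfrak f$. Thus
\begin{equation}\label{fe}
\Lambda_\chi(u)=\epsilon_\chi u^N\overline\Lambda_\chi(1/u),\qquad \epsilon_\chi=\det(-\Theta_\chi),
\end{equation}
where the bar conjugates coefficients. Hardy's function is $Z_\chi(t)=\epsilon_\chi^{-1/2}q^{\mathrm iNt/2}L(\frac12+\mathrm it,\rho\otimes\chi)$.

Let $\mathbb X$ be a random completely multiplicative function, with the $\mathbb X(P)$ independent and uniform on the unit circle for primes $P\nmid Q$, with $\mathbb X(P)=0$ for $P\mid Q$, and with $\mathbb X(\infty)=1$. For monic $a,b$ and a $k$-element set $S\subset\{1,\dots,2k\}$, let $D_S(\uu)$ be the coefficientwise expectation of
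\[
\mathbb X(a)\overline{\mathbb X}(b)\prod_{i\notin S}\Lambda_{\mathbb X}(u_i)\prod_{j\in S}\overline\Lambda_{\mathbb X}(1/u_j).
\]
This is an Euler product, and we shall see that $B_S=D_S\prod_{i\notin S,\,j\in S}(1-u_i/u_j)$ continues holomorphically across $|u_i|=1$. The arithmetic factor is $c_k(\rho,Q)=B_S(1,\dots,1)>0$, taken with $a=b=1$.

\begin{thm}\label{shifted}
Let $k\ge1$ and $r\ge2$. There are $q_0$ and $\delta>0$, depending only on $kr$, with the following property. Let $q\ge q_0$, let $\rho$ be admissible of dimension $r$, and let $Q$ be prime to $\mathfrak f$. For monic $a,b$ prime to $Q$ of degree at most $\delta n$, and for $\frac12\le|u_i|\le2$,
\begin{equation}\label{main}
\E\,\chi(a)\overline\chi(b)\prod_{i=1}^k\Lambda_\chi(u_i)\prod_{j=k+1}^{2k}u_j^N\overline\Lambda_\chi(1/u_j)
=\sum_{|S|=k}D_S(\uu)\prod_{j\in S}u_j^N+O_{k,q,\rho}(q^{-\delta n})
\end{equation}
as $n\to\infty$. The singularities of the sum on the right are removable.
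\end{thm}

The main term is the one given by the recipe of \cite{CFKRS}. Prime $Q$ corresponds to the conductor aspect, and $Q=T^n$ to the $t$-aspect \cite{Sawin1}. Differentiation gives the conjecture of \cite{KW} in these families.

\begin{thm}\label{joint}
Under the same hypotheses, let $0\le M\le k$ and $n_1,n_2\ge0$ be integers, and put $\nu=2Mn_1+2(k-M)n_2$. Then, uniformly in $Q$,
\begin{align*}
\E\,|L^{(n_1)}(\tfrac12,\rho\otimes\chi)|^{2M}|L^{(n_2)}(\tfrac12,\rho\otimes\chi)|^{2k-2M}
&=\Big(a_{k,M}(n_1,n_2)+O\Big(\frac{\log n}n\Big)\Big)c_k(\rho,Q)N^{k^2+\nu}(\log q)^\nu,\\
\E\,|Z_\chi^{(n_1)}(0)|^{2M}|Z_\chi^{(n_2)}(0)|^{2k-2M}
&=\Big(b_{k,M}(n_1,n_2)+O\Big(\frac{\log n}n\Big)\Big)c_k(\rho,Q)N^{k^2+\nu}(\log q)^\nu.
\end{align*}
\end{thm}

As in \cite{BDPW,MPPR}, the lower bound on $q$ grows with the order of the moment. Nothing is proved here about number fields.

\subsection{A brief summary of the methods}

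Put $h=kr$. The functional equation turns the moment into a sum of Dirichlet coefficients of $\rho^{\oplus2k}$ over the solutions of a congruence $f\equiv\gamma_1\cdots\gamma_h$ modulo $Q$. We detect the congruence with a dual variable $\omega$ and apply a sheaf-theoretic form of stationary phase. Up to a small set, the critical locus is $\gamma_l=\omega$, $f=\omega^h$. Each simple zero of $\omega$ contributes a factor $\bigwedge^h(\rho^{\oplus2k})$.

When $r\ge2$ this representation can have more invariants than the conjecture has main terms. The central point is that the double zeros of $\omega$ impose the Pl\"ucker relations (Lemma \ref{plucker}). Only decomposable invariants survive. These are the subrepresentations $\rho^{\oplus k}\subset\rho^{\oplus2k}$, and they account for the sets $S$ in \eqref{main}.

Several ideas come from earlier work. Singular loci were used to study such sums by Hast and Matei \cite{HM} and Sawin \cite{Sawin2}. Our stationary phase is Sato's microlocalisation, in the $\ell$-adic form of \cite{Verdier,AS}. The spectral sequence in Proposition \ref{model} is modelled on Totaro's \cite{Totaro}, and controlling higher homology through the ring in degree zero is an idea of \cite{EVW}. The final passage from Schur coefficients to \eqref{main} follows Sawin \cite{Sawin1}.

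\subsection{Notation}

We fix $\overline{\mathbb Q}_\ell\cong\mathbb C$ and work over $\kappa=\overline{\mathbb F}_q$, of characteristic $p$, except when taking traces. The constant sheaf is $\one$, Tate twists are omitted, and ``locally'' refers to strict henselisations. We use perverse sheaves as in \cite{BBD}. In particular, for $Y$ locally closed,
\begin{equation}\label{amp}
K\in\pD^{\le j}\quad\Longrightarrow\quad H^i_c(Y,K)=0\ \text{ for }\ i>j+\dim(Y\cap\operatorname{supp}K).
\end{equation}

For open $U\subset\A^1$, $\Sym^mU$ is the space of monic polynomials of degree $m$ with roots in $U$, and $\CF_m(U)$ is its cubefree locus. A sheaf $\mathcal G$ on $U$ has a symmetric power $\mathcal G^{(m)}$ on $\Sym^mU$, with stalk $\bigotimes_z\Sym^{\operatorname{ord}_zf}\mathcal G_z$ at $f$. If $\mathcal G[1]$ is perverse, so is $\mathcal G^{(m)}[m]$. For a polynomial, $\dv$ denotes the divisor of its finite zeros.

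Let $\F_0$ be the middle extension sheaf of $\rho$, lisse on $U_0\subset\A^1$. Put
\[
E=\overline{\mathbb Q}_\ell^{\,2k},\qquad \F=\F_0\otimes E,\qquad \V=\textstyle\bigwedge^h\F|_{U_0}.
\]
Thus $\F$ has rank $2h$, and $h\ge2$. All our constructions are functorial in $\F$, so they carry polynomial actions of $\GL(E)$ and split into isotypic parts indexed by partitions $\lambda$. Define the \emph{excess} $\ex(\lambda)=\lambda_{k+1}+\dots+\lambda_{2k}$. By the Littlewood--Richardson rule, tensoring with a polynomial representation of degree $j$ raises the excess by at most $j$.

The constants $C$ and $\eta>0$, and the constants in $O(\cdot)$ before the final two proofs, depend only on $h$. We take $\eta$ small, and then $n$ large in terms of $k,q,\rho$. Constants in $\ll$ may depend on $k,q,\rho$.

\section{Lemmas and propositions}

For a complex $K$ and a function $W$ on a variety $V$, define a complex on $V$ by
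\[
\phi(K,W)=R\Psi_{t\to0}\big(K\otimes\LL_\psi(W/t)\big).
\]
Here $\LL_\psi$ is an Artin--Schreier sheaf and $R\Psi$ denotes nearby cycles on $V\times\A^1_t$. We use the following standard properties \cite[\S4]{Illusie2}.

\begin{itemize}
\item[(V1)] $\phi$ commutes with proper direct images and with tensoring by lisse sheaves. For any $\tau:V'\to V$ there is a natural map $\tau^*\phi(K,W)\to\phi(\tau^*K,W\circ\tau)$, which is an isomorphism where $\tau$ is smooth.
\item[(V2)] $\phi(K_1\boxtimes K_2,W_1+W_2)=\phi(K_1,W_1)\boxtimes\phi(K_2,W_2)$.
\item[(V3)] $\phi$ is exact for the perverse $t$-structure.
\end{itemize}

\begin{lem}\label{reduction}
Let $F:V\to\A^e$ be a morphism, and let $\phi=\phi(K\boxtimes\one,\xi\cdot F)$ on $V\times\A^e_\xi$. Then $\phi$ is supported over $F^{-1}(0)$, and $R\Gamma_c(\{x\}\times\A^e,\phi)=K_x[-2e]$ when $F(x)=0$. Moreover
\begin{equation}\label{basic}
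\phi(\one,v)=0\ \text{ on }\A^1,\qquad \phi(\one,x\cdot\xi)=\one_{\{0\}}[-2e]\ \text{ on }\A^{2e}.
\end{equation}
\end{lem}

\begin{proof}
For $t\ne0$, place $K$ on the graph $v=F/t$ in $V\times\A^e_v$. The nearby cycles of this complex form Verdier's specialisation $\mathrm{Sp}(K)$. It is supported over $F^{-1}(0)$, and its restriction to $v=0$ is $K|_{F^{-1}(0)}$ (\cite[\S8, (SP5)]{Verdier}, proved in full in \cite[\S3]{Var}).

The Fourier transform in $v$ of the complex on the graph is $K\otimes\LL_\psi(\xi\cdot F/t)$. Fourier transform commutes with nearby cycles, since in each variable its kernel, extended by zero to $\PP^1_v\times\A^1_\xi$, is universally locally acyclic over $\PP^1_v$ \cite[1.3.1.2]{Laumon}. So $\phi$ is the Fourier transform of $\mathrm{Sp}(K)$, and Fourier inversion gives the first claims. For \eqref{basic} take $F=1$ on a point, and $F=x$ on $\A^e$.
\end{proof}

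\begin{lem}\label{flow}
Let $\sigma$ map a neighbourhood of $(x,0)$ in $V\times\A^1_v$ to $V$, with $\sigma(\cdot,0)$ the identity. Suppose that $\sigma^*K\cong K\boxtimes\one$ locally at $(x,0)$ and that $\partial_v(W\circ\sigma)(x,0)\ne0$. Then $\phi(K,W)_x=0$.
\end{lem}

\begin{proof}
At $(x,0)$ the map $\sigma$ is smooth, and $W\circ\sigma$ may replace $v$ as an \'etale coordinate over $V$. Apply (V1), (V2) and \eqref{basic}.
\end{proof}

The next lemma lets us replace congruence conditions by characters.

\begin{lem}\label{fourier}
Let $K$ be a complex on a connected commutative affine group $J$. Suppose that $H_c^j(J,K\otimes\LL)=0$ for all $j>j_0$ and all multiplicative rank one local systems $\LL$. Then the stalks of $K$ vanish in degrees above $j_0$.
\end{lem}

\begin{proof}
First let $J$ be a torus. The Mellin transform of the dual $\mathbb DK$ is a perfect complex with fibres $R\Gamma(J,\mathbb DK\otimes\LL)$, and this transform is $t$-exact and conservative \cite[\S\S3.3--3.4]{GL}. The fibres vanish below degree $-j_0$, hence so does the complex. Thus $K\in\pD^{\le j_0}$.

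In general $J$ is the product of a torus and a unipotent group. By the first case, the unshifted Fourier transform along the unipotent factor has stalks in degrees at most $j_0$. Fourier inversion \cite{Saibi} gives the same for $K$.
\end{proof}

We now describe the contribution of $e$ zeros of $\omega$. Let $\R_e$ be the space of $(f,\gamma_1,\dots,\gamma_h,\xi)$ with $f\in\Sym^{he}U_0$, $\gamma_l\in\Sym^eU_0$, and $\xi$ a polynomial of degree less than $he$. Put
\[
\Gamma=\gamma_1\cdots\gamma_h,\qquad W_e=\Res_\infty(\xi f\,dT/\Gamma),
\]
and regard $\xi$ as a class modulo $\Gamma$. Let $\J_e$ be the space of pairs $(A,u)$ with $A\in\Sym^eU_0$ and $u$ a unit modulo $A^{h-1}$. It has dimension $he$, and embeds in $\R_e$ by $f=A^h$, $\gamma_l=A$, $\xi=uA$. Define
\[
\Phi_e=\phi(\F^{(he)},W_e)[2he]\big|_{\J_e}.
\]
Sheaves on $\Sym^eU_0$ are pulled back to $\J_e$ without change of notation. We study $\Phi_e$ with an explicit Morse lemma.

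\begin{lem}\label{morse}
Let a polynomial $\xi$, monic polynomials $p_\alpha$, and a quotient $R$ of monic polynomials depend on parameters. Take as further variables monic $A_\alpha$ and polynomials $y_\alpha$ with $\deg y_\alpha<\deg A_\alpha$, and put $C_\alpha=p_\alpha A_\alpha+y_\alpha$. Then
\[
\Res_\infty\Big(\xi R\prod_\alpha\frac{p_\alpha A_\alpha}{C_\alpha}\,dT\Big)=\Res_\infty(\xi R\,dT)+y\cdot s,
\]
where $y$ lists the coefficients of the $y_\alpha$ and $s$ is a vector of regular functions. Consider a point where $y=0$, $R=1$, and each $\xi/C_\alpha$ is a polynomial prime to $A_\alpha$. There $s=0$ and $\partial s/\partial A$ is invertible.
\end{lem}

\begin{proof}
Expand $\prod(1-y_\alpha/C_\alpha)-1$ as a telescoping sum to obtain $s$. On $y=0$ we have $s_{\alpha,j}=-\Res_\infty(\xi RT^jdT/C_\alpha)$. This involves no other $A_{\alpha'}$ and vanishes at the given point. Its derivative there in the direction $\dot A$ is $\Res_\infty((\xi/C_\alpha)T^j\dot A\,dT/A_\alpha)$, which is a perfect pairing on $\kappa[T]/A_\alpha$.
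\end{proof}

\begin{lem}\label{local}
\begin{itemize}
\item[(a)] $\Phi_e[he]$ is perverse.
\item[(b)] For coprime $A_1,A_2$ there are associative isomorphisms
$\Phi_{e_1+e_2}(A_1A_2,u)\cong\Phi_{e_1}(A_1,uA_2)\boxtimes\Phi_{e_2}(A_2,uA_1)$.
\item[(c)] On the squarefree locus $\Phi_e\cong\V^{(e)}$. This is natural in $\F$, and compatible with (b) up to scalars.
\end{itemize}
\end{lem}

\begin{proof}
(a) On the support of $\phi(\F^{(he)},W_e)$ we have $f=\Gamma$ by Lemma \ref{reduction}. Translating $\gamma_l$ in Lemma \ref{flow} gives $\gamma_l\mid\xi$. So on the open set $\deg\gcd(\xi,\Gamma)\le e$ the support lies in the closed subset $\J_e$. Apply (V3).

(b) Factor $f=f_1f_2$, and likewise each $\gamma_l$, according to the roots of $A_1$ and $A_2$. Summing residues at the two groups of roots gives $W_e=W_{e_1}+W_{e_2}$, with $\xi_1=\xi f_2/\Gamma_2\bmod\Gamma_1$ and $\xi_2=\xi f_1/\Gamma_1\bmod\Gamma_2$. This change of variables is \'etale, so (V2) applies.

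(c) Pass to the finite cover $f=f_1\cdots f_h$, along the section $f_l=A$. There $\boxtimes_l\F^{(e)}$ is lisse. Lemma \ref{morse}, for the pairs $(A_\alpha,C_\alpha)=(f_l,\gamma_l)$, gives $W_e=y\cdot s$ with $(y,s)$ smooth. By \eqref{basic}, $\phi[2he]$ on this section is $(\F^{\otimes h})^{(e)}$ tensored with a constant line.

Locally the cover has group $S_h^e$, and $\F^{(he)}$ is the sheaf of invariants. So $\Phi_e$ is the corresponding subsheaf of invariants. It remains to see that each $S_h$ acts on the line by its sign character. By (b) we may take $e=1$. A trivial action would give $\Phi_1\ne0$ when $\F$ is replaced by $\one$. But then we may translate $f$ in Lemma \ref{flow}, and $\xi\ne0$ forces $\Phi_1=0$.
\end{proof}

Next we construct a model for the double zeros. Let $\I\subset\Sym^2\V$ be a lisse subsheaf. Given $j$ disjoint pairs in $\{1,\dots,e\}$, take the diagonal in $U_0^e$ on which paired coordinates agree. Put on it the external product of $\I^*$ for each pair and $\V^*$ for each unpaired index, in degree $j$. The restriction maps $\V^*\boxtimes\V^*\to\I^*$, with the usual alternating signs, make these sheaves an $S_e$-equivariant complex. Let $\mathcal C_e$ be the invariant part of its direct image on $\Sym^eU_0$, and put $\K_e=\mathbb D(\mathcal C_e[2e])$.

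The $j$-th term is a summand of a finite direct image of a lisse sheaf on a smooth variety of dimension $e-j$. Hence $\K_e[e]$ is perverse, and the stalks of $\K_e$ lie in degrees $[0,e/2]$. On coprime factorisations, $\K_{e_1+e_2}=\K_{e_1}\boxtimes\K_{e_2}$.

Let $\jmath$ be the inclusion of the squarefree locus. Subobjects and images below are perverse ones, after the appropriate shift.

\begin{lem}\label{plucker}
For a suitable $\I$, the image of $\Phi_2\to R\jmath_*\V^{(2)}$ is $\K_2$. For $z\in U_0$, every common zero in $\bigwedge^h\F_z^*$ of the quadrics in $\I_z$ is decomposable.
\end{lem}

\begin{proof}
The kernel of $\jmath_!\V^{*(2)}[2]\to\V^{*(2)}[2]$ is $\Sym^2\V^*[1]$ on the discriminant. By duality, the subobjects of $R\jmath_*\V^{(2)}$ of full generic rank are exactly the complexes $\K_2$. The same holds on $\J_2$, which is smooth over $\Sym^2U_0$ with connected fibres \cite[4.2.6]{BBD}. This defines $\I$.

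Locally at $z$ the sheaf $\F$ is constant. By naturality, $\I_z$ is a $\GL(\F_z)$-submodule of
\[
\Sym^2{\textstyle\bigwedge^h}\F_z=\bigoplus_{0\le j\le h/2}M_j,\qquad M_j\text{ irreducible of highest weight }(2^{h-2j},1^{4j}).
\]
The part of $\F^{(2h)}$ of weight $(m_i)$ is the direct image of $\one$ from the space of factorisations $f=\prod f_i$ with $\deg f_i=m_i$. For the weight $(2^h)$, Lemma \ref{morse} shows that this part of $\Phi_2$ is lisse. So $M_0\not\subset\I_z$.

For the weight $(2^{h-2},1^4)$ write $f=f_1\cdots f_{h-2}\prod_{i=1}^4(T-x_i)$. Apply Lemma \ref{morse} to the pairs $(f_l,\gamma_l)$ for $l\le h-2$, and to $(T-x_3,\gamma_{h-1})$ and $(T-x_4,\gamma_h)$. In the last two, the $p_\alpha$ are the Euclidean quotients $T-b_1$ and $T-b_2$. With $P=(T-b_1)(T-b_2)$ we have $R=(T-x_1)(T-x_2)/P$, and
\[
W_2=y\cdot s+(b_1+b_2-x_1-x_2)\Res_\infty\frac{\xi(T-x_1)dT}P-(x_1-b_1)(x_1-b_2)\Res_\infty\frac{\xi\,dT}P .
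\]
The factors displayed have independent differentials. By (V1) and (V2), we are reduced to $\phi_0=\phi(\one,v_1v_2v_3)$ on $\A^3$, with the origin lying over the discriminant.

The complex $\phi_0$ is supported on the three axes and equals $\one[-2]$ on them away from the origin. If $\I_z$ had no vector of this weight, then $\phi_0[3]$ would have the quotient $\one_L[1]$, where $L$ is the $v_3$-axis. Applying \eqref{amp} to the kernel would give $H_c^4(L,\phi_0)\ne0$. But $R\Gamma_c(L,\phi_0)=\one[-2]$ by Lemma \ref{reduction}.

This weight occurs only in $M_0$ and $M_1$, so $M_1\subset\I_z$. The module $M_1$ is spanned by the three-term Pl\"ucker quadrics in all bases, and its common zeros are the decomposable vectors \cite{EM}.
\end{proof}

From now on $\I$ is this sheaf.

\begin{lem}\label{filtration}
On the cubefree locus, let $F_c\Phi_e$ be the largest subobject supported where $A$ has at least $c$ double roots. Then $F_c\Phi_e/F_{c+1}\Phi_e$ is the direct image, from the space of factorisations $A=B^2A'$ with $\deg B=c$, of
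\[
F_c\Phi_{2c}(B^2,uA')\boxtimes\K_{e-2c}(A').
\]
\end{lem}

\begin{proof}
Locally $\Phi_e$ is an external product of copies of $\Phi_1=\V$ and of $\Phi_2$, and $\Phi_2/F_1\Phi_2=\K_2\subset R\jmath_*\V^{(2)}$. Because of this inclusion, the $c$-th graded piece of the product filtration has no subobject supported where there are more than $c$ double roots. So $F_c$ is locally the product filtration.

In particular $\Phi_e/F_1\Phi_e$ and $\K_e$ are subobjects of $R\jmath_*\V^{(e)}$ which agree locally, hence globally. For general $c$, Lemma \ref{local}(b) and adjunction for the \'etale multiplication map send the direct image of $F_c\Phi_{2c}\boxtimes\Phi_{e-2c}$ to $F_c\Phi_e$. The local description shows that this induces the stated isomorphism.
\end{proof}

The following proposition is where the conjectured main terms are singled out.

\begin{prop}\label{model}
There is $c_0=c_0(k,\rho)$ with the following property. Let $U\subset U_0$ be open and non-empty, let $\LL$ be a rank one local system on $U$, and let $e\ge0$. Every $\lambda$ occurring in $H_c^{2e-i}(\CF_e(U),\K_e\otimes\LL^{(e)})$ satisfies $\ex(\lambda)\le c_0+2hi$.
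\end{prop}

\begin{proof}
We first prove this with $\Sym^eU$ in place of $\CF_e(U)$. For $j=0,1$ put
\[
V_j=H^j(U,\V^*\otimes\LL^{-1})^*,\qquad I_j=H^j(U,\I^*\otimes\LL^{-2})^* .
\]
Filter $\mathcal C_e$ by its terms, apply the K\"unneth formula, and dualise. We get a spectral sequence converging to the groups $H_c^{2e-i}$. Its first page, summed over $e$, is
\[
\Sym V_0\otimes{\textstyle\bigwedge} I_0\otimes{\textstyle\bigwedge} V_1\otimes\Sym I_1 .
\]
The four kinds of generators have $i=0,1,1,2$ respectively, and polynomial degrees $h,2h,h,2h$. The differential is the derivation dual to the cup product followed by $\V^*\otimes\V^*\to\I^*$. It maps $I_0\to\Sym^2V_0$ and $I_1\to V_0\otimes V_1$. Filtering by the degree in $I_1$, we find that every constituent of the limit occurs in $H\otimes\bigwedge V_1\otimes\Sym I_1$, where $H$ is the Koszul homology of $I_0\to\Sym V_0$. It suffices to bound the excess in $H$.

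The module $H$ is finitely generated over $\Sym V_0$. Its support consists of sections of $\V^*\otimes\LL^{-1}$ on which $\I$ vanishes. By Lemma \ref{plucker}, a non-zero such section defines a subspace of $\F_{0,z}^*\otimes E^*$ of dimension $kr$ that is stable under monodromy. Since $\F_0$ is geometrically irreducible, this subspace is $\F_{0,z}^*\otimes E'$ with $\dim E'=k$.

So the support is either the origin or an equivariant image of $(E^*)^k$. Its reduced coordinate ring $\mathcal O$ embeds in $\Sym(E^{\oplus k})$, which has excess zero by Cauchy's formula. Now $H$ has a finite filtration by quotients of modules $\mathcal O\otimes E''$, with $E''$ a finite-dimensional polynomial representation. Hence its excess is bounded. The bound is uniform: only finitely many monodromy characters $\LL$ give $V_0\oplus I_0\ne0$, and these spaces do not change when $U$ shrinks.

We pass to $\CF_e(U)$ by induction on $e$, for all $U$ at once. By excision we need only consider constituents of $H_c^{2e-i-1}$ of its complement. Stratify the complement by the degree $e_1\ge3$ of the cubefull part $w$. This part moves in dimension at most $e_1/3$, and the stalk of $\K_{e_1}$ at $w$ has degree at most $e_1/2$. The fibre over $w$ is $\CF_{e-e_1}(U\setminus w^{-1}(0))$. If degree $2(e-e_1)-i'$ of the fibre contributes, then
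\[
i'\le i+1-\tfrac56e_1\le i-\tfrac12e_1 .
\]
The excess is therefore at most $c_0+2hi'+he_1\le c_0+2hi$.
\end{proof}

We turn to the global problem. Fix a monic $Q'\mid Q$ of degree $n'\ge1$, an integer $m\le3hn$, and $a,b\in\Fq[T]$ prime to $Q$, not necessarily monic, of degree at most $\eta^3n$. Let $U_Q=\A^1\setminus Q^{-1}(0)$, and put
\begin{gather*}
X=\Sym^mU_Q\times(\Sym^{n-1}U_Q)^h,\qquad d=\dim X,\qquad G=(\kappa[T]/Q')^\times,\\
\pi:X\to G,\quad \pi(f,\gamma)=\frac{af}{b\gamma_1\cdots\gamma_h},\qquad \D=R\pi_!\F^{(m)} .
\end{gather*}

\begin{lem}\label{semi}
For $j>d$, all composition factors of $\pH^j(\D)$ are constant.
\end{lem}

\begin{proof}
Let $\mathcal G$ be $\F_0$ or $\one$ on $U_Q$. Define $\mu:G\times U_Q\to G$ by $\mu(g,x)=g(T-x)^{\pm1}$, and put $\Xi K=R\mu_!(K\boxtimes\mathcal G)$. Ordering all roots shows that $\D$ is a summand of a sum of complexes obtained from a skyscraper sheaf by $d$ such operations. They preserve constant complexes, and send perverse sheaves into $\pD^{\le2}$. So it suffices to show that a simple perverse $K$ with $\pH^2(\Xi K)\ne0$ is constant.

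Let $K'$ be a simple quotient of $\pH^2(\Xi K)$. Adjunction gives a non-zero map $K\boxtimes\mathcal G\to\mu^*K'$. Both sides are simple perverse sheaves after a shift by one, so it is an isomorphism. Restricting to a general $x$ shows that $\mathcal G$ has rank one, so $\mathcal G=\one$.

Thus $K$ is invariant under the family of translations by $(T-x)/(T-x_0)$. These generate $G$, so $K$ is lisse, and its pull-back along $U_Q^j\to\Sym^jU_Q\to G$ is constant. The first map is a connected finite cover with a one-point fibre. For large $j$ the second is an open part of an affine space bundle. Both are surjective on fundamental groups, so $K$ is constant.
\end{proof}

\begin{lem}\label{betti}
The total dimensions of $H_c^*(\pi^{-1}(1),\F^{(m)})$ and $H_c^*(X,\F^{(m)})$ are at most $C^n$.
\end{lem}

\begin{proof}
We follow the method of \cite{Katz2}. Adjoin inverses of $f$ and the $\gamma_l$ modulo $Q$ as variables, and detect all equations with $\LL_\psi$. Up to shift, the groups become $H_c^*(\A^D,K)$, where $D=O(n)$ and $K=\F^{(m)}\otimes\LL_\psi(F)[D]$ is perverse, with $\deg F=O(1)$. Let $K_j$ be the perverse restriction of $K$ to a general affine subspace of codimension $j$. Artin vanishing and the weak Lefschetz theorem \cite[Appendix]{Katz1} give $H_c^j(K)=0$ for $j<0$, and
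\[
\dim H_c^j(K)\le\dim H_c^0(K_j)\le\chi_c(K_j)+\chi_c(K_{j+1})\qquad(j\ge0).
\]

Let $\F'$ be a sum of $2h$ extensions by zero of $\one$, with the same stalk dimensions as $\F$. We may replace $\F$ by $\F'$ in these Euler characteristics. Indeed, by the theorem of Deligne and Illusie \cite{Illusie1}, $\chi_c$ of a lisse sheaf depends only on the Brauer traces, on its reduction modulo $\ell$, of the $p$-elements in the inertia groups of a normal compactification. Apply this on smooth strata where the pattern of roots of $f$ is constant, compactified over $\PP^m$. If a power of such an element fixes a root $z$, it acts on $\F_z$ through a $p$-element of an inertia group of $\PP^1$. This action is trivial by tameness. So the traces for $\F^{(m)}$ and $\F'^{(m)}$ agree.

Finally, $\F'^{(m)}$ is a sum of at most $C^n$ direct images of $\one$ from spaces of factorisations $f=f_1\cdots f_{2h}$. Each gives an exponential sum with $O(n)$ variables and equations of degree $O(1)$. Its total Betti number is at most $C^n$ by \cite[Theorem 12]{Katz2}.
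\end{proof}

Let $\Omega$ be the space of multiples $\omega$ of $Q/Q'$ with $\deg\omega<n$. It is dual to $\kappa[T]/Q'$ under
\[
\langle\omega,g\rangle=\sum_{Q(z)=0}\Res_z(g\omega\,dT/Q).
\]
For $\omega\ne0$ put $[\omega]=\dv\omega+(n-1-\deg\omega)\infty$. Compactify $X$ to $\overline X$ by letting $f$ and the $\gamma_l$ be effective divisors on $\PP^1$. Place $\F^{(m)}$ on the graph of $\pi$, and extend it by zero to a sheaf $K$ on $\overline X\times G$. From now on
\[
\phi=\phi(K\boxtimes\one,W),\qquad W=\langle\omega,g-1\rangle,\qquad\text{on }\overline X\times G\times\Omega .
\]
This complex lies in $\pD^{\le d+n'}$ and is supported on $g=1$. Let $\mathfrak r$ be the reduced divisor of the finite ramified points of $\rho$.

\begin{lem}\label{support}
If $\phi$ has a non-zero stalk at a point with $\omega\ne0$, then $\gamma_l=[\omega]$ for every $l$, and $f\le2h([\omega]+\mathfrak r)$.
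\end{lem}

\begin{proof}
Locally at $z\in\PP^1$, the tame sheaf $\F$ is filtered by $2h$ sheaves of rank one. Each is constant or, if $z$ is ramified, possibly a Kummer sheaf extended by zero. So the factor of $\F^{(m)}$ belonging to the roots near $z$ is filtered by direct images from spaces of factorisations into $2h$ divisors. On each factor $F$ the sheaf is constant or a Kummer sheaf in $F(z)$. By (V1) we may work on these spaces.

Let $F$ be such a factor, and put $\mathfrak n=\dv Q+\infty+\mathfrak r$. Or let $F=\gamma_l$, and put $\mathfrak n=\dv Q+\infty$. The form $\theta=\omega\,dT/Q$ has divisor $(\theta)=[\omega]-\dv Q-\infty$. It suffices to prove $F\le(\theta)+\mathfrak n$.

Choose a coordinate $x$ on $\PP^1$ whose pole avoids $F$ and $\mathfrak n$, and represent these divisors by monic polynomials $F(x)$ and $M(x)$. For a polynomial $y(x)$, divide: $My=FB+H$ with $\deg H<\deg F$. Then
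\[
F-vH\equiv F\,(1+vB)\pmod M .
\]
Let $B_\infty$ be the value of $B$ at $T=\infty$. Define $\sigma$ by replacing $F$ with $F-vH$ and multiplying $g$ by $\big((1+vB)/(1+vB_\infty)\big)^{\pm1}$, with the minus sign for $\gamma_l$. Near $v=0$ this preserves the graph of $\pi$ and its complement, and it multiplies $F(z)$ by a unit for $z\in\mathfrak n$. So it preserves the sheaf locally. At $g=1$, $v=0$ the residue theorem gives
\[
\pm\partial_v(W\circ\sigma)=\langle\omega,B-B_\infty\rangle=-\Res_{x=\infty}(B\theta)=-\Res_{x=\infty}(yM\theta/F).
\]
By Lemma \ref{flow} this vanishes for all $y$. Hence $M\theta/F$ has no pole on the $x$-line, as required.
\end{proof}

Call a set \emph{thin} if its dimension is at most $n-\eta^3n/2$. Let $\mathcal B$ consist of $\infty$, the points of $\mathfrak r$ and the roots of $Qab$. Let $\Sigma$ be the closed subset of $\{\omega\ne0\}$ on which $g=1$, all $\gamma_l=[\omega]$, and $af/(b\omega^h)$ is constant. Here a divisor is represented by the polynomial of its finite part. A point of $\Sigma$ is determined by $\omega$.

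\begin{lem}\label{offdiag}
The part of the support of $\phi$ in $\{\omega\ne0\}\setminus\Sigma$ is thin.
\end{lem}

\begin{proof}
By Lemma \ref{support} this part is quasi-finite over $\Omega$. Call a zero of $[\omega]$ ordinary if it is simple and outside $\mathcal B$. The locus with more than $\eta^3n$ other zeros, counted with multiplicity, is thin, and we discard it.

Write $af/(b\omega^h)=R_1/R_2$ in lowest terms; it is not constant. Our point lies in the closure of the graph and has $g=1$, so $af$ and $b\omega^h$ are linearly dependent modulo $Q'$. Hence
\[
c_1R_1\equiv c_2R_2\pmod{Q''},\qquad Q''=Q'/\gcd(Q',\omega^h),\qquad (c_1,c_2)\ne(0,0).
\]
Since $Q/Q'$ divides $\omega$, we have $\deg Q''=n-O(\eta^3n)$. By Lemma \ref{support}, $R_1R_2$ has multiplicity at most $h$ at each ordinary zero, and has $O(\eta^3n)$ other roots. So $Q''$ divides neither $R_i$. It follows that $c_1c_2\ne0$, that both $R_i$ are units modulo $Q''$, and that one of them has degree at least $\deg Q''$.

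That one has at least $s=\lceil n/2h\rceil$ distinct ordinary roots. Its monic factor belonging to $s$ of them has degree less than $\deg Q''$, so the congruence determines this factor from the remaining factors. Thus $s$ zeros of $\omega$ are determined, up to finitely many choices, by the others. The dimension is at most $n-s$.
\end{proof}

On $\Sigma$ write $\omega=wA$, where the monic polynomial $A$ collects the zeros outside $\mathcal B$ of multiplicity at most two. With $w$ and $e=\deg A$ fixed, $A$ ranges over $\CF_e(U)$, where $U=\PP^1\setminus(\mathcal B\cup w^{-1}(0))$. Let $Y\subset\CF_e(U)$ be the open set with fewer than $\eta n$ double roots.

For a divisor $\dd=\dv D+j\infty$ with $j\ge1$, put
\[
J_\dd=(\kappa[T]/D)^\times\times\big(1+T^{-1}\kappa[T^{-1}]\bmod T^{-j}\big),\qquad \iota(A)=(A,\,A/T^{\deg A})\in J_\dd .
\]

\begin{lem}\label{split}
Suppose $e>n-\eta^3n$ and $\phi|_Y\ne0$. Then $m-he=O(\eta^3n)$, and
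\[
\phi|_Y\cong\iota^*\mathcal A\otimes\Phi_e(A,w/Q)[-d].
\]
Here $\dd$ is supported outside $U$ and has degree $O(\eta^3n)$. The complex $\mathcal A$ on $J_\dd$ has stalks in degrees at most $\deg\dd$, and $\GL(E)$ acts on it with polynomial degree $m-he$.
\end{lem}

\begin{proof}
The first claim follows from Lemma \ref{support}. Pass to an \'etale neighbourhood of $Y$ by splitting $f$ and each $\gamma_l$ into a part $\sharp$ near the roots of $A$ and a remaining part $\flat$, and writing $g=g^\flat f^\sharp/\Gamma^\sharp$. Then $K=K^\flat\boxtimes\F^{(he)}$, where $K^\flat$ lives on the graph $g^\flat=af^\flat/(b\Gamma^\flat)$. We restrict the $\flat$ variables to the closure $V^\flat$ of this graph, which has dimension $d-2he$. They are constant along $Y$. Put $\omega'=g^\flat\omega\bmod Q$. The residue theorem gives
\[
W=\langle\omega,g^\flat-1\rangle+W_e(f^\sharp,\gamma^\sharp,\xi),\qquad \xi=\omega'/Q\bmod\Gamma^\sharp .
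\]

Let $\dd=\dv b+\sum_l\gamma_l^\flat+(1+\deg a+m-he)\infty$. The condition $[\omega]\ge\dd+\dv(Q/Q')$ defines a subbundle of $\Omega$ over $V^\flat$ of corank $\deg\dd$. On it the first term of $W$ vanishes. Indeed, over the graph, the form $(af^\flat/(b\Gamma^\flat)-1)\omega\,dT/Q$ has poles only at roots of $Q$, so its residues there sum to zero. This extends to $V^\flat$ by continuity. Trivialise the quotient bundle near our point. Both $K$ and $W$ are then pulled back along a map
\[
\tau\ \text{ to }\ (V^\flat\times\A^{\deg\dd})\times\R_e .
\]
On $Y$, the coordinate in $\A^{\deg\dd}$ is a function of $\iota(A)$. By (V2) and (V3), the lemma will follow once the natural map of (V1) for $\tau$ is shown to be an isomorphism along $Y$.

This is a local question at a point $A=B^2A'$ with $A'$ squarefree and $c=\deg B<\eta n$. Split the $\sharp$ variables again, and factor the part of $f^\sharp$ near $A'^h$ into $h$ factors near $A'$. By (V1) it suffices to work on this finite cover, as our sheaf is a summand of the direct image. The sheaf in the new factors is locally constant. Lemma \ref{morse} gives
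\[
W_e=W_{2c}+y\cdot s,
\]
where $W_{2c}$ involves $\xi$ only modulo the part of $\Gamma^\sharp$ near $B^{2h}$. So the data on the target of $\tau$ are pulled back by a smooth map to $V^\flat\times\A^{\deg\dd}\times\R_{2c}\times\{(y,s)\}$.

The composite of this map with $\tau$ is smooth as well. The residues of $\omega Q'/Q$ modulo $\dd$ and $B^{2h}$ are independent, since $\deg\dd+2hc\le n'$. They do not involve the new factors, and the derivative of $s$ in those factors is invertible by the computation in Lemma \ref{morse}. Applying (V1) to both smooth maps proves the claim.
\end{proof}

\section{Main results}

Call a partition $\lambda$ of $m$ \emph{remote} if $\ex(\lambda)\ge n/25$ or $|m-hn|\ge n/25$. The following vanishing theorem is the geometric content of Theorem \ref{shifted}.

\begin{thm}\label{vanishing}
A remote $\lambda$ does not occur in $H_c^j(\{\omega\ne0\},\phi)$ for $j>j_1:=d+2n-\eta^3n/2$.
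\end{thm}

\begin{proof}
By \eqref{amp}, thin sets contribute nothing above degree $j_1$. By Lemma \ref{offdiag} we may restrict to $\Sigma$, which we stratify by the lower semicontinuous function $e=\deg A$. The strata with $e\le n-\eta^3n$ are thin. So is the closed part of any stratum where $A$ has at least $\eta n$ double roots.

Multiplication of coprime polynomials is \'etale, so on each stratum $w$ is a regular function of $\omega$. It moves in dimension at most $n-e$, and the remaining fibres are the sets $Y$. If $\phi|_Y\ne0$, Lemma \ref{split} gives $m=hn+O(\eta^3n)$, so that $\ex(\lambda)\ge n/25$. It suffices to show that $\lambda$ does not occur in
\begin{equation}\label{goal}
H_c^j(Y,\iota^*\mathcal A\otimes\Phi_e)\qquad\text{for }j>2e-\eta^3n .
\end{equation}
We use the filtration of Lemma \ref{filtration}, cut off at $c_1=\lceil\eta^2n\rceil$.

First consider $F_{c_1}\Phi_e$. Near a point of $Y$ write $A=A_1A_2$, where $A_1$ is near the double part and $A_2$ is squarefree. Up to a lisse factor, $F_{c_1}\Phi_e$ is pulled back along $(A_1,wA_2/Q)\in\J_{\deg A_1}$. This map is smooth because $\deg A_2\ge h\deg A_1$. So $F_{c_1}\Phi_e|_Y\in\pD^{\le e}$, with support of dimension at most $e-c_1$. By \eqref{amp} it contributes only in degrees at most $2e-\eta^2n+O(\eta^3n)$.

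Now consider the graded piece of index $c<c_1$. It is defined on all of $\CF_e(U)$. The locus with exactly $c'$ double roots has dimension $e-c'$, and the stalks there have degree at most $c'+O(\eta^2n)$. Hence $\CF_e(U)\setminus Y$ has cohomology only in degrees at most $2e-\eta n+O(\eta^2n)$, and we may replace $Y$ by $\CF_e(U)$.

Write $A=B^2A'$ as in Lemma \ref{filtration}, and fix $B$. This costs $2c$ in cohomological degree. With $e'=e-2c$ and $U'=U\setminus B^{-1}(0)$, we are left with
\[
R\Gamma_c(\CF_{e'}(U'),\iota^*\mathcal A'\otimes\K_{e'})=R\Gamma_c(J_{\dd'},\mathcal A'\otimes R\iota_!\K_{e'}),
\]
where $\dd'=\dd+2h\dv B$ and $\mathcal A'$ combines $\mathcal A$ with $F_c\Phi_{2c}$. The dimension of $J_{\dd'}$, the top cohomological degree of $\mathcal A'$ and its polynomial degree are all $O(\eta^2n)$. So only the isotypic parts of $\K_{e'}$ of excess at least $n/30$ can contribute to $\lambda$.

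A multiplicative local system on $J_{\dd'}$ pulls back under $\iota$ to some $\LL^{(e')}$. By Proposition \ref{model} and Lemma \ref{fourier}, those isotypic parts of $R\iota_!\K_{e'}$ have stalks in degrees at most $2e'-(n/30-c_0)/2h$. They contribute only in degrees at most $2e-n/(60h)+O(\eta^2n)$.

For small $\eta$, all three bounds are below $2e-\eta^3n-1$. This proves \eqref{goal}.
\end{proof}

Let $\rho_\lambda(f)$ be the Frobenius trace function of the multiplicity sheaf of $\lambda$ in $\F^{(m)}$.

\begin{prop}\label{sums}
If $\lambda$ is remote, then
\[
\Big|\sum_{\substack{\chi\bmod Q'\\ \chi\ne1}}\ \sum_{(f,\gamma)\in X(\Fq)}\rho_\lambda(f)\,\chi(\pi(f,\gamma))\Big|\le C^nq^{d/2+n-\eta^3n/4}.
\]
\end{prop}

\begin{proof}
Let $\D_\lambda$ be the multiplicity complex in $\D$, with perverse truncations $\D'$ in degrees at most $d$ and $\D''$ in degrees above $d$. By Lemma \ref{semi}, $\D''$ is lisse, so $\phi(\D'',W)$ is supported on $\omega=0$. By (V1) and Theorem \ref{vanishing}, $\phi(\D',W)$ has no compactly supported cohomology on $\omega\ne0$ above degree $j_1$. Its stalk at $\omega=0$ has degree at most $d+n'\le j_1$, by (V3). Lemma \ref{reduction} now shows that the stalk $\D'_1$ has degree at most $j_1-2n'$.

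Write $t_s$ for trace functions over $\mathbb F_{q^s}$, and put
\[
\mathcal S_s=\#G(\mathbb F_{q^s})\,t_s(\D_\lambda,1)-\sum_{g\in G(\mathbb F_{q^s})}t_s(\D_\lambda,g).
\]
The sum to be bounded is $\mathcal S_1$. The composition factors of $\D''$ are geometrically constant, so its trace function is constant and cancels in $\mathcal S_s$. The complex $\D'$ has weights at most $0$, by \cite{Deligne} and \cite[5.4.1]{BBD}, and $H_c^j(G,\D')=0$ for $j>d+n'$. Hence $|\mathcal S_s|\,q^{-sj_1/2}$ is bounded as $s\to\infty$.

By Lemma \ref{betti}, and since $G$ has total Betti number at most $2^n$, we can write $\mathcal S_s=\sum\pm\alpha_i^s$ with at most $C^n$ terms. After cancelling equal terms of opposite sign, every $\alpha_i$ has $|\alpha_i|\le q^{j_1/2}$. Take $s=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{shifted}]
Take $\delta=\eta^3/8$, and call a quantity \emph{negligible} if it is $\ll C^nq^{-2\delta n}$. The sum over even primitive characters is
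\begin{equation}\label{orth}
\sum_\chi\chi(x)=\frac1{q-1}\sum_{c\in\Fq^\times}\sum_{Q'\mid Q}\mu(Q/Q')\sum_{\chi\bmod Q'}\chi(cx)\qquad((x,Q)=1).
\end{equation}
The trivial characters cancel on the right, and $Q$ has at most $2^n$ monic divisors. Taking $x=1$ shows that the family has $\gg(q/2)^n$ members.

\emph{Schur coefficients.} By \eqref{fe}, the left side of \eqref{main} is
\[
\mathcal M(\uu)=\E\,\chi(a)\overline\chi(b)\,\overline\epsilon_\chi^{\,k}\prod_{i=1}^{2k}\Lambda_\chi(u_i).
\]
At each place, one of $\rho$ and $\chi$ is unramified. So the product formula for root numbers \cite[3.2.1.1]{Laumon} gives
\[
\epsilon_\chi=\epsilon_0\,\chi(\mathfrak f_0)\Big(q^{-(n-2)/2}\sum_{\gamma\text{ monic},\ \deg\gamma=n-1}\chi(\gamma)\Big)^r .
\]
Here $\mathfrak f_0$ is the finite part of the conductor, the bracket is minus the root number of $\chi$, and $\epsilon_0$ has modulus one and is independent of $\chi$.

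Let $\Lambda_\infty$ be the Euler factor at infinity, which is also independent of $\chi$. With $s_\lambda$ the Schur polynomial,
\[
\prod_i\frac{\Lambda_\chi(u_i)}{\Lambda_\infty(u_i)}=\sum_\lambda s_\lambda(\uu)\,q^{-|\lambda|/2}\sum_{\deg f=|\lambda|}\rho_\lambda(f)\chi(f),
\]
and only $\lambda_1\le N+r$ occurs. Apply \eqref{orth} and Proposition \ref{sums}, with $ca$ and $b\mathfrak f_0^k$ in place of $a$ and $b$. The coefficient of $s_\lambda$ in $\mathcal M/\prod\Lambda_\infty(u_i)$ is then negligible for remote $\lambda$. Every other $\lambda$ lies within $\ell^1$-distance $3n/25+O(1)$ of $(N^k,0^k)$.

Define the polynomial $\Delta=\prod_{i<j}(u_i-u_j)\prod_i\Lambda_\infty(u_i)^{-1}$. By the Weyl character formula, the coefficients of $\Delta\mathcal M$ are negligible outside the $\ell^1$-balls of radius $n/8$ about the exponents of the monomials $\uu_S^N=\prod_{j\in S}u_j^N$. These balls are disjoint.

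\emph{Diagonal terms.} For each $S$, \eqref{fe} gives
\[
\mathcal M=\uu_S^N\ \E\,\chi(a)\overline\chi(b)\prod_{i\notin S}\Lambda_\chi(u_i)\prod_{j\in S}\overline\Lambda_\chi(1/u_j).
\]
A coefficient of $\Delta\mathcal M$ in the ball for $S$ is therefore a combination of averages $\E\chi(F)\overline\chi(F')$, with $F,F'$ monic of degree at most $n/2$. The weights have total size $\ll C^nq^{n/16}$. If $F\ne F'$, the terms of \eqref{orth} with $\deg Q'>n/2$ vanish, so the average is $\ll C^nq^{-n/2}$. The terms with $F=F'$ give the corresponding coefficient of $\Delta\uu_S^ND_S$.

\emph{Continuation.} Let $q^{-1/8}\le|u_i|\le q^{1/8}$. At a prime $P\nmid Qab\mathfrak f_0$, with $|P|=q^{\deg P}$, the Euler factor of $D_S$ is
\[
1+\frac{|\operatorname{tr}\rho(\mathrm{Frob}_P)|^2}{|P|}\sum_{i\notin S,\,j\in S}(u_i/u_j)^{\deg P}+O(|P|^{-3/2}).
\]
The product over $i,j$ of the $L$-functions of $\rho\otimes\rho^*$ at $q^{-s}=u_i/(qu_j)$ has the same expansion. By geometric irreducibility and \cite{Deligne}, that $L$-function has no zero in $|q^{-s}|<q^{-1/2}$, and its only pole there is simple and at $q^{-s}=1/q$. There are $O(n)$ other places, each with a bounded factor. So $B_S$ is holomorphic and $\ll C^n$ in our region. By Cauchy's estimate, the coefficient of $\uu^{\mathbf j}$ in $\Delta D_S$ is $\ll C^nq^{-\|\mathbf j\|_1/8}$.

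\emph{Conclusion.} Let $\mathcal T$ be the product of the annuli $2^{-i}\le|u_i|\le2^i$. For large $q$, the three steps show that $\Delta\big(\mathcal M-\sum_S\uu_S^ND_S\big)$ is negligible on $\mathcal T$. The sum over $S$ is symmetric and has at most simple poles along $u_i=u_j$, so it is holomorphic. On the distinguished boundary of $\mathcal T$ we have $|\Delta|\gg1$. By the maximum principle, $\mathcal M-\sum_S\uu_S^ND_S$ is negligible throughout $\mathcal T$. Finally choose $q_0$ so that $C\le q_0^\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{joint}]
Take $a=b=1$ and $u_i=e^{z_i/N}$ with $|z_i|=i$. The function $B_S$ is a fixed holomorphic function, positive at $(1,\dots,1)$, divided by the Euler factors that would occur at the primes $P\mid Q$. At $(1,\dots,1)$ each such factor lies between $1$ and $1+O(1/|P|)$, and on our torus it changes by $O(\deg P/(n|P|))$. Since $\sum_{P\mid Q}\deg P/|P|\ll\log n$, we obtain
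\[
B_S(\uu)=c_k(\rho,Q)\big(1+O(\log n/n)\big),\qquad c_k(\rho,Q)\gg n^{-O(1)} .
\]
The autocorrelation formula for the CUE \cite{CFKRS0} is
\[
\mathcal M_N(\uu):=\int_{\mathbb U(N)}\prod_{i\le k}\Lambda_A(u_i)\prod_{j>k}u_j^N\Lambda_{A^*}(1/u_j)\,dA=\sum_S\frac{\uu_S^N}{\prod_{i\notin S,\,j\in S}(1-u_i/u_j)} .
\]
Each term is $O(N^{k^2})$ on the torus. Theorem \ref{shifted} therefore gives
\[
\mathcal M(\uu)=c_k(\rho,Q)\big(\mathcal M_N(\uu)+O(N^{k^2-1}\log N)\big).
\]
Multiply by $\prod_{j>k}u_j^{-N}$ for $L$, or by $\prod_iu_i^{-N/2}$ for $Z_\chi$. Both factors are bounded. Cauchy's formula in the $z_i$ then compares all derivatives at $z=0$.

A derivative in $s$ or $t$ is a derivative in $z_i$ multiplied by $N\log q$, up to a factor of modulus one. On the CUE side, derivatives in $u$ and in $\log u$ give the same joint moments up to relative error $O(1/N)$, and the leading coefficients are $a_{k,M}(n_1,n_2)$ and $b_{k,M}(n_1,n_2)$ \cite{KW}. This proves both formulae.
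\end{proof}

\section{Numerical data}

Let $\rho$ come from a non-isotrivial elliptic curve in characteristic at least $5$, so that $N=2n-4+\deg\mathfrak f$. Write $c_k=c_k(\rho,Q)$. For large fixed $q$, the constants tabulated in \cite{KW} give
\begin{align*}
\E\,|L(\tfrac12,\rho\otimes\chi)|^4&\sim\frac{c_2}{12}N^4,\\
\E\,|L'(\tfrac12,\rho\otimes\chi)|^4&\sim\frac{61\,c_2}{10080}N^8(\log q)^4,\\
\E\,Z_\chi''(0)^2Z_\chi'(0)^2&\sim\frac{19\,c_2}{3628800}N^{10}(\log q)^6,\\
\E\,Z_\chi''(0)^6&\sim\frac{11593\,c_3}{2^{18}\cdot3^7\cdot5^2\cdot7^3\cdot11\cdot13\cdot17}N^{21}(\log q)^{12}.
\end{align*}

\end{document}
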